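\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\title{A free subgroup meeting every conjugacy class and a problem on invariable generation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that the principal congruence subgroup of level three in
$\Sp_4(\ZZ[i])$ has a proper free subgroup meeting every conjugacy class.
One generator is adjoined for each class, and disjoint cones keep the
stabilizer of a lattice vector trivial. By solving a Pell equation we
show that no proper subgroup can meet every class once a noncentral
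involution is added to the congruence subgroup. This gives an invariably
generated arithmetic group with a subgroup of index two that is not
invariably generated. The question of Wiegold and of Kantor, Lubotzky and
Shalev on subgroups of finite index therefore has a negative answer for
linear groups, for residually finite groups and for finitely presented
groups.
\end{abstract}

\section{Introduction}
Wiegold \cite{W}, and later Kantor, Lubotzky and Shalev in Problem 1 of
\cite{KLS}, asked whether invariable generation passes to subgroups of
finite index. A group is invariably generated if no proper subgroup meets
all of its conjugacy classes. After counterexamples had been found by
small cancellation, Cox \cite[(Q1)]{Cox} asked in which classes of groups
the answer is positive; see also \cite{CT}. We settle this for linear,
for residually finite and for finitely presented groups.

Let $\OO$ be the ring of integers of an imaginary quadratic field
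$K=\QQ(\sqrt{-d})\subset\CC$, where $d$ is a positive integer. Let
$\Sp_4$ be the group of the form
\[
 \omega(x,y)=x_1y_2-x_2y_1+x_3y_4-x_4y_3,
\]
let $\Gamma(N)$ be the kernel of reduction modulo $N$ in $\Sp_4(\OO)$,
and put $\sigma_0=\operatorname{diag}(1,1,-1,-1)$.

\begin{theorem}\label{main}
Let $\Lambda$ be a subgroup of finite index in $\Sp_4(\OO)$.
\begin{enumerate}
\item[(a)] Suppose that $\Lambda$ has no involution other than $-1$, and
no element of infinite order with eigenvalue $\sqrt{-1}$. Then a subgroup
of infinite index meets every conjugacy class of $\Lambda$. If $\Lambda$
is torsion-free, this subgroup can be taken free of countably infinite
rank.
\item[(b)] If $\Lambda$ contains an involution other than $-1$, then
$\Lambda$ is invariably generated.
\end{enumerate}
Consequently $\Gamma(3)\rtimes\langle\sigma_0\rangle$ is invariably
generated, and its subgroup $\Gamma(3)$ of index two is not. A subgroup
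of finite index in $\Gamma(2)$ is invariably generated if and only if it
contains an involution other than $-1$.
\end{theorem}

These groups are arithmetic lattices in $\Sp_4(\CC)$. They are thus
finitely presented, linear over $\ZZ$ and residually finite, and they
have property (T). Corollary~\ref{tf} gives a torsion-free linear example
as well. The theorem leaves undecided those $\Lambda$ which have no
noncentral involution but have an element of infinite order with
eigenvalue $\sqrt{-1}$.

Minasyan \cite{Min} and Goffer and Lazarovich \cite{GL} constructed the
first counterexamples, also with index two. Their groups are invariably
generated by two elements and contain nonabelian free subgroups, so by
\cite[Theorem 1.1]{KLS} they are not linear. Up to index two they are
direct limits of nonelementary hyperbolic groups along epimorphisms. A
finite presentation would make them hyperbolic, which is excluded by
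Gelander's theorem that nonelementary convergence groups are not
invariably generated \cite{Gel}. To our knowledge no linear, residually
finite or finitely presented counterexample has been published. For
linear groups, invariable generation by a \emph{finite} set does pass to
subgroups of finite index, again by \cite[Theorem 1.1]{KLS}.

Part (a) adapts Gong's construction of a regular affine action on
$\ZZ^2$ \cite{Gong}. There one generator is adjoined for each missing
orbit, intervals of the coordinate $x_1/x_2$ are reserved for it in
advance, and the stabilizer of a base point stays trivial. Gong's local
lemma prescribes the image of the base point under the new generator;
our Lemma~\ref{local} prescribes its conjugacy class. Ping-pong was used
to meet all conjugacy classes in \cite{Gel}, and by Gelander and Meiri
\cite{GM} for certain arithmetic groups of higher rank.

Part (b) starts from the fact that a symplectic transvection commutes
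with its conjugate by any involution, an instance of the generalized
identities studied by Tomanov \cite{Tom}. A Pell equation then forces a
Heisenberg subgroup. The passage from there to finite index follows the
strategy of Venkataramana \cite{V87} and of Singh and Venkataramana
\cite{SV}, and ends with a theorem of Tits \cite{Tits}.

\section{Domains for cyclic subgroups}
Let $e_1,\dots,e_4$ be the standard basis of $\CC^4$. We use the standard
Hermitian norm and its operator norm. For $u\in\CC^4$ put
$E_ux=\omega(u,x)u$. Then $E_u^2=0$, the transvections $1+tE_u$ are
symplectic, and $hE_uh^{-1}=E_{hu}$ for symplectic $h$. Fix an integer
$M\ge1$ such that all $M$th powers in $\Sp_4(\OO)$ lie in $\Lambda$. Thus
\begin{equation}\label{level}
 1+tE_u\in\Lambda\qquad(t\in M\OO,\ u\in\OO^4).
\end{equation}

For $j\ge1$ put $u_j=je_1+e_2$ and
\[
 D_j=\{x\in\CC^4:\ |x_1-jx_2|<|x_2|/4,\ |x_3|<|x_2|,\ |x_4|<|x_2|\}.
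\]
The set $D_j$ is open, is invariant under nonzero scalars, contains $u_j$
and omits $e_1$. If $x\in D_i$ with $i\ne j$, then
$|\omega(u_j,x)|=|x_1-jx_2|\ge\frac34|x_2|$, while
$\|x\|\le|x_1-jx_2|+(j+3)|x_2|$. Hence
\begin{equation}\label{far}
 \|x\|\le(2j+5)\,|\omega(u_j,x)|
 \qquad\text{for }x\in\{e_1\}\cup\bigcup_{i\ne j}D_i .
\end{equation}
Say that a subgroup of $\Lambda$ is \emph{placed at $j$} if each of its
nonscalar elements maps $\{e_1\}\cup\bigcup_{i\ne j}D_i$ into $D_j$.
In the two lemmas of this section $\Lambda$ satisfies the hypotheses of
Theorem~\ref{main}(a).

\begin{lemma}\label{transverse}
Let $\gamma\in\Lambda$ be nonscalar. There is a nonempty open set
$\Omega\subset\CC^4$ such that, for every $p\in\Omega$,
\[
 \inf_\delta\frac{|\omega(p,\delta p)|}{\|\delta\|}>0,
\]
where $\delta$ runs through the nonscalar powers of $\gamma$.
\end{lemma}
\begin{proof}
For a matrix $S$ define $S^*$ by $\omega(Sx,y)=\omega(x,S^*y)$, and put
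$q_S(p)=\omega(p,Sp)$. The polarization of $q_S$ is
$\omega(x,(S-S^*)y)$, so $q_S=0$ exactly when $S=S^*$. A nonscalar
$\delta\in\Lambda$ has $\delta^*=\delta^{-1}\ne\delta$, and therefore
$q_\delta\ne0$. This proves the lemma when $\gamma$ has finite order.

Let $\gamma$ have infinite order. For symplectic $\delta$ we have
$q_{\delta^{-1}}=-q_\delta$ and $\|\delta^{-1}\|=\|\delta\|$, so only
positive powers need be considered. It is enough to find $p_0$ with
\begin{equation}\label{liminf}
 \liminf_{m\to\infty}\frac{|q_{\gamma^m}(p_0)|}{\|\gamma^m\|}>0 .
\end{equation}
Indeed, the functions $q_{\gamma^m}/\|\gamma^m\|$ are uniformly Lipschitz
near $p_0$. A positive lower bound then holds on a ball about $p_0$ for
all $m$ beyond some $m_0$, and we remove from that ball the zero sets of
the finitely many nonzero forms $q_{\gamma^m}$ with $1\le m\le m_0$.

Suppose first that the spectral radius $\rho$ of $\gamma$ exceeds $1$.
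Among the eigenvalues of modulus $\rho$ choose $\lambda$ with a Jordan
block of the largest size, say $r+1$. Then $\|\gamma^m\|=O(m^r\rho^m)$.
The generalized eigenspaces for $\lambda$ and $\lambda^{-1}$ are totally
isotropic and are dual under $\omega$. Choose $x$ in the first and $y$ in
the second with $\omega(y,(\gamma-\lambda)^rx)\ne0$, and put $p_0=x+y$.
Since $\gamma^my\to0$,
\[
 q_{\gamma^m}(p_0)=\omega(y,\gamma^mx)+\omega(x,\gamma^my)
 \sim\binom mr\lambda^{m-r}\,\omega(y,(\gamma-\lambda)^rx),
\]
which gives \eqref{liminf}.

Otherwise all eigenvalues have modulus one. Choose $k\ge1$ with
$\gamma^k\in\Gamma(3)$. The matrix $(\gamma^k-1)/3$ has entries in the
discrete ring $\OO$ and spectral radius at most $2/3$, so it is
nilpotent. Thus $\gamma^k=\exp(kX)$, where $X\ne0$ is nilpotent, commutes
with $\gamma$ and satisfies $X^*=-X$. The matrix $s=\gamma\exp(-X)$ is
symplectic, has the same eigenvalues as $\gamma$, and satisfies $s^k=1$.

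Let $r$ be maximal with $X^r\ne0$. If $r=2$, then $X$ has a single Jordan
block of size three, so $X^2$ has rank one. This is impossible, because
$(X^2)^*=X^2$ makes the form $\omega(x,X^2y)$ alternating. Hence $r$ is
$1$ or $3$, and for $1\le j\le k$
\[
 s^jX^r-(s^jX^r)^*=(s^j+s^{-j})X^r .
\]
The right side is nonzero, since $\gamma^j$ has neither $\sqrt{-1}$ nor
its inverse as an eigenvalue. Choose $p_0$ outside the zero sets of the
$k$ nonzero forms $q_{s^jX^r}$. The expansion
$\gamma^m=m^rs^mX^r/r!+O(m^{r-1})$ now gives \eqref{liminf}.
\end{proof}

\begin{lemma}\label{local}
For every nonscalar $\gamma\in\Lambda$ and every $j\ge1$ there is
$c\in\Lambda$ such that $\langle c\gamma c^{-1}\rangle$ is placed at $j$.
\end{lemma}
\begin{proof}
Write $u=u_j$. Since $K^4$ is dense in $\CC^4$, the set $\Omega$ of
Lemma~\ref{transverse} contains a vector of $K^4$ that is not orthogonal
to $u$. Clearing denominators gives $p\in\OO^4$ and $\varepsilon>0$ with
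$\omega(u,p)\ne0$ and $|\omega(p,\delta p)|\ge\varepsilon\|\delta\|$ for
all nonscalar powers $\delta$ of $\gamma$. For a positive multiple $n$ of
$M$ put $c=(1+nE_u)(1+nE_p)$, which lies in $\Lambda$ by \eqref{level}.
Then
\[
 c=n^2E_uE_p+O(n),\qquad c^{-1}=n^2E_pE_u+O(n).
\]
From $E_p\delta E_p=\omega(p,\delta p)E_p$ and
$E_uE_pE_u=-\omega(u,p)^2E_u$ we obtain
\[
 c\delta c^{-1}=-n^4\,\omega(u,p)^2\,\omega(p,\delta p)\,E_u
 +O(n^3\|\delta\|).
\]
So $c\delta c^{-1}$ is a nonzero multiple of $E_u+R$ with
$\|R\|\le C/n$, where $C$ depends on neither $\delta$ nor $n$. For $x$ as
in \eqref{far}, the vector $(E_u+R)x/\omega(u,x)$ lies within
$(2j+5)C/n$ of $u$. When $n$ is large, all such vectors belong to $D_j$.
\end{proof}

\section{Meeting the conjugacy classes}
\begin{proof}[Proof of part (a) of Theorem~\ref{main}]
List the nonscalar elements of $\Lambda$ as $\gamma_1,\gamma_2,\dots$,
and begin with the group $Z=\Lambda\cap\{\pm1\}$. At stage $j$ use
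Lemma~\ref{local} to adjoin a conjugate $g_j$ of $\gamma_j$ such that
$\langle g_j\rangle$ is placed at $j$. The resulting group
$H=\langle Z,g_1,g_2,\dots\rangle$ meets every conjugacy class of
$\Lambda$.

Consider a product $s_k\cdots s_1$ with $k\ge1$, in which $s_i$ is a
nonscalar power of $g_{j_i}$ and consecutive indices $j_i$ differ. By
induction on $k$ it maps $e_1$ into $D_{j_k}$, and so it does not map
$e_1$ to $\pm e_1$. Every element of $H\setminus Z$ is such a product up
to sign. Hence $H/Z$ is the free product of the images of the groups
$\langle g_j\rangle$, and the stabilizer of $e_1$ in $H$ is trivial. The
stabilizer of $e_1$ in $\Lambda$ contains $1+ME_{e_1}$, which has
infinite order. Thus $H$ has infinite index. If $\Lambda$ is
torsion-free, then $Z$ is trivial and the $g_j$ form a free basis of $H$.
\end{proof}

\section{The involution and a Pell equation}
In this section $\Lambda$ contains an involution other than $-1$, and
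$H\le\Lambda$ meets every conjugacy class of $\Lambda$. Put $V=K^4$ and
$G=\Sp_4(K)$. By Jordan's theorem, a finite group is not covered by the
conjugates of a proper subgroup. So $H$ maps onto every finite quotient
of $\Lambda$, and $H=\Lambda$ as soon as $H$ has finite index.

By a \emph{polynomial} we mean a function $M_4(K)\to\QQ$ that is a
polynomial with rational coefficients in the coordinates for a
$\ZZ$-basis of $M_4(\OO)$. Inversion on $G$ is the restriction of the
linear map $h\mapsto h^*$, so polynomials may also involve $h^{-1}$.

\begin{lemma}\label{dense}
A polynomial that vanishes on $H$ vanishes on $G$. A polynomial whose
values on $H$ are rational squares takes only square values on $G$.
\end{lemma}
\begin{proof}
Let $f$ be a polynomial and $g\in G$. Since $G$ is generated by
transvections, $g=\prod_i(1+t_iE_{v_i})$ with $t_i\in K$ and
$v_i\in\OO^4$. Let $\ell$ be a prime that divides neither $M$ nor the
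denominators of the $t_i$ and of the coefficients of $f$. Replace each
$t_i$ by an element of $M\OO$ congruent to it modulo $\ell$. By
\eqref{level} this gives an element of $\Lambda$ congruent to $g$. As $H$
and $\Lambda$ have the same reduction modulo $\ell$, some $h\in H$
satisfies $f(h)\equiv f(g)\pmod\ell$. Finally, a rational number that is
zero modulo almost all primes is zero, and one that is a square modulo
almost all primes is a square.
\end{proof}

Taking norms extends the first assertion to $K$-valued functions. The
group $H$ contains an involution $\sigma\ne-1$ and a transvection
$1+ME_v$ with $0\ne v\in\OO^4$. Put $Y=Hv$, so that $1+ME_y\in H$ for all
$y\in Y$. The eigenspaces $V_+$ and $V_-$ of $\sigma$ are orthogonal
nondegenerate planes, and we write $x=x_++x_-$ accordingly. We have
$\omega(\sigma x,y)=\omega(x,\sigma y)$ and $\omega(x,\sigma x)=0$. In
particular $E_xE_{\sigma x}=E_{\sigma x}E_x=0$. For $0\ne z\in V$,
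\begin{equation}\label{witt}
 z^\perp\setminus Kz\ \subset\ \{h\sigma h^{-1}z:h\in G\}\ \subset\ z^\perp .
\end{equation}
For the first inclusion take $u\in z^\perp\setminus Kz$. The vectors
$z+u$ and $z-u$ are independent and orthogonal, so Witt's theorem gives
$h\in G$ with $h^{-1}(z\pm u)\in V_\pm$. Then $h\sigma h^{-1}z=u$.

\begin{lemma}\label{pell}
There are $w,w'\in Y$ with $w_+=w'_+\ne0$ and $\omega(w_-,w'_-)\ne0$.
\end{lemma}
\begin{proof}
Since $G$ is transitive on nonzero vectors, Lemma~\ref{dense} gives
$y\in Y$ with $y_+\ne0$ and $y_-\ne0$. For $w\in V$ put
$\alpha(w)=\omega(y,w)$ and $\beta(w)=\omega(\sigma y,w)$, so that
\begin{equation}\label{halves}
 2\omega(y_\pm,w_\pm)=\alpha(w)\pm\beta(w).
\end{equation}
We first look for $w\in Y$ for which $\alpha(w)/\beta(w)$ is a rational
number other than $0$ and $\pm1$.

The functional $\beta$ vanishes on $Ky$ but not on $y^\perp$. By
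\eqref{witt} and Lemma~\ref{dense} there is $h\in H$ such that the vector
$w_0=h\sigma h^{-1}y\in Y$ has $\alpha(w_0)=0$ and
$\beta_0=\beta(w_0)\ne0$. By \eqref{halves}, the vectors
$y,\sigma y,w_0,\sigma w_0$ form a basis of $V$. Hence
\[
 A=\omega(y,x),\quad B=\omega(\sigma y,x),\quad
 a=\omega(x,w_0),\quad b=\omega(\sigma x,w_0)
\]
are linear coordinates for $x\in V$. If $x\in Y$ and $(m,n)\in\ZZ^2$,
then $Y$ contains
\[
 w=(1+ME_x)^m(1+ME_{\sigma x})^nw_0=w_0+M(ma\,x+nb\,\sigma x),
\]
and for this vector
\[
 \alpha=M(maA+nbB),\qquad \beta=\beta_0+M(maB+nbA).
\]

For $\lambda,\mu\in K$ let $[\lambda,\mu]\in\QQ$ be the coefficient of
$\sqrt{-d}$ in $\lambda\bar\mu$. This alternating form vanishes exactly
when $\lambda,\mu$ are dependent over $\QQ$, and
$[\nu\lambda,\nu\mu]=|\nu|^2[\lambda,\mu]$. Expanding gives
$[\alpha,\beta]=M(P+MQ)$, where
\begin{align*}
 P(m,n)&=[aA,\beta_0]\,m+[bB,\beta_0]\,n,\\
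 Q(m,n)&=|a|^2[A,B]\,m^2+(|A|^2-|B|^2)[a,b]\,mn-|b|^2[A,B]\,n^2 .
\end{align*}
The discriminant of $Q$ is
\[
 \Delta=(|A|^2-|B|^2)^2[a,b]^2+4|ab|^2[A,B]^2\ \ge\ 0 .
\]
Consider the point $x\in V$ with $A=1+\sqrt{-d}$ and $B=\bar A$, with any
$a$ satisfying $[aA,\beta_0]\ne0$, and with $b=(d+\sqrt{-d})/a$. At this
point $\Delta=16d(d+1)$, so $\Delta\,[aA,\beta_0]^2$ is not a square. By
Lemma~\ref{dense} the latter expression is also a nonsquare at some
$x\in Y$. Fix such an $x$. Then $[aA,\beta_0]\ne0$, and $Q$ has positive
nonsquare discriminant.

Completing the square, write
$P(\xi)+MQ(\xi)=M(Q(\xi-\xi_0)-Q(\xi_0))$ with $\xi_0\in\QQ^2$. Here
$\xi_0\ne0$ because $P\ne0$. Pell's equation provides a hyperbolic matrix
$T\in\SL_2(\ZZ)$ preserving $Q$. After passing to a power we may assume
that $T$ is the identity modulo a common denominator of the entries of
$\xi_0$. The points $\xi_0-T^k\xi_0$, $k\in\ZZ$, are then infinitely many
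integral zeros of $P+MQ$.

A rational line contains at most two of these zeros, since $Q$ has no
nontrivial rational zero. None of the affine functions
$\alpha,\beta,\alpha+\beta,\alpha-\beta$ of $(m,n)$ is identically zero,
as one sees at $(1,0)$ for the first and at $(0,0)$ for the others. So
each vanishes at no more than two of the zeros. Any other zero gives
$w\in Y$ with $\alpha/\beta\in\QQ\setminus\{0,\pm1\}$.

For this $w$ choose nonzero integers $j,k$ with $j\alpha+k\beta=0$, and
put
\[
 w'=(1+ME_y)^j(1+ME_{\sigma y})^kw
   =w+M(j\alpha\,y+k\beta\,\sigma y)=w+2Mj\alpha\,y_- .
\]
Then $w'\in Y$ and $w'_+=w_+$. By \eqref{halves}, $w_+\ne0$ and
$\omega(w_-,w'_-)=Mj\alpha(\beta-\alpha)\ne0$.
\end{proof}

For $0\ne z\in V$ and $a\in z^\perp$ define $U_z(a)\in G$ by
\[
 U_z(a)x=x+\omega(z,x)a+\omega(a,x)z .
\]
Direct calculation gives $U_z(\lambda z)=1+2\lambda E_z$ and
\[
 U_z(a)U_z(b)=U_z\bigl(a+b+\tfrac12\omega(a,b)z\bigr),\qquad
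 U_z(a)U_z(b)U_z(a)^{-1}U_z(b)^{-1}=U_z\bigl(\omega(a,b)z\bigr).
\]
Let $L(z)$ be the set of $a\in z^\perp$ such that $U_z(ma)\in H$ for some
integer $m\ge1$. It is closed under rational multiples, because
$U_z(a)^k=U_z(ka)$. If $U_z(ma)$ and $U_z(mb)$ lie in $H$, then so do
$U_z(m^2\omega(a,b)z)$ and
\[
 U_z(2ma)\,U_z(2mb)\,U_z\bigl(m^2\omega(a,b)z\bigr)^{-2}
 =U_z\bigl(2m(a+b)\bigr).
\]
Thus $L(z)$ is a $\QQ$-subspace of $z^\perp$, and
\begin{equation}\label{bracket}
 a,b\in L(z)\ \Longrightarrow\ \omega(a,b)z\in L(z).
\end{equation}
Also $L(hz)=hL(z)$ for $h\in H$.

The root elements for a symplectic basis $f_1,\dots,f_4$, with
$\omega(f_1,f_2)=\omega(f_3,f_4)=1$, are the matrices $1+\lambda E_{f_i}$
for $1\le i\le4$ and $U_{f_i}(\lambda f_j)$ for $i\in\{1,2\}$,
$j\in\{3,4\}$. We use the following theorem of Tits \cite{Tits}; see also
\cite{V94}. \emph{For every nonzero ideal $I$ of $\OO$, the root elements
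for the standard basis with $\lambda\in I$ generate a subgroup of finite
index in $\Sp_4(\OO)$.}

\begin{proof}[Proof of part (b) of Theorem~\ref{main}]
For $w\in Y$ with $w_+\ne0$, the group $H$ contains
\[
 (1+ME_w)(1+ME_{\sigma w})^{-1}=1+M(E_w-E_{\sigma w})=U_{w_+}(2Mw_-).
\]
Take $w,w'$ from Lemma~\ref{pell}, and put $z=w_+$, $a=w_-$, $b=w'_-$ and
$t=\omega(a,b)\ne0$. Then $a,b\in L(z)$. By \eqref{bracket}, $H$ contains
$1+mtE_z$ for some integer $m\ge1$.

We claim that $L(z)=z^\perp$. For $h\in H$ put $u=h\sigma h^{-1}z$. The
transvection $1+mtE_u$ lies in $H$ and fixes $z$, so it preserves $L(z)$.
Therefore
\begin{equation}\label{move}
 t\,\omega(u,x)\,u\in L(z)\qquad\text{for all }x\in L(z).
\end{equation}
For fixed $x$, apply to the left side any $\QQ$-linear functional on $V$
that vanishes on $L(z)$. The result is a polynomial in $h$ vanishing on
$H$, and hence on $G$. By \eqref{witt}, statement \eqref{move} holds for
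all $u\in z^\perp\setminus Kz$, and it is trivial for $u\in Kz$.
Polarizing, we obtain
\[
 t\bigl(\omega(u,x)u'+\omega(u',x)u\bigr)\in L(z)
 \qquad(u,u'\in z^\perp,\ x\in L(z)).
\]
The choice $x=a$, $u=b$, $u'\in Kz+Ka$ shows that $Kz+Ka\subset L(z)$.
The choice $x=b$, $u=a$, $u'\in Kb$ shows that $Kb\subset L(z)$. Since
$z^\perp=Kz+Ka+Kb$, the claim follows.

By Lemma~\ref{dense} there is $z'\in Hz$ with $\omega(z,z')\ne0$, and
$L(z')=z'^\perp$. Extend $f_1=z$ and $f_2=z'/\omega(z,z')$ to a
symplectic basis $f_1,\dots,f_4$ of $V$. Then $L(f_i)=f_i^\perp$ for
$i=1,2$. For $j=3,4$ the identity
$U_{f_j}(\lambda f_i)=U_{f_i}(\lambda f_j)$ gives
$Kf_1+Kf_2\subset L(f_j)$, and \eqref{bracket} gives
$Kf_j\subset L(f_j)$. So every root element for this basis has a positive
power in $H$.

Each of the eight families of root elements is additive in $\lambda$, and
$\OO$ is a finitely generated abelian group. Hence there is an integer
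$N\ge1$ such that $H$ contains all these root elements with
$\lambda\in N\OO$. By the theorem of Tits, $H$ contains a subgroup of
finite index in the stabilizer in $G$ of $\OO f_1+\dots+\OO f_4$. That
stabilizer is commensurable with $\Lambda$. Thus $H$ has finite index in
$\Lambda$, and $H=\Lambda$.
\end{proof}

\section{The subgroups of index two}
\begin{proof}[Completion of the proof of Theorem~\ref{main}]
If $\lambda$ is an eigenvalue of an element of $\Gamma(N)$, then
$(\lambda-1)/N$ is an algebraic integer. For $N\ge2$ this excludes
$\lambda=\sqrt{-1}$, so parts (a) and (b) give the stated criterion for
subgroups of finite index in $\Gamma(2)$. For $N=3$ it excludes every
root of unity other than $1$, because all conjugates of $(\lambda-1)/3$
would have modulus less than one. Hence $\Gamma(3)$ is torsion-free and
satisfies the hypotheses of (a). It is normalized by $\sigma_0$, and (b)
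applies to $\Gamma(3)\rtimes\langle\sigma_0\rangle$.
\end{proof}

\begin{corollary}\label{tf}
There is a torsion-free, finitely presented group, linear over $\ZZ$,
that is invariably generated and has a subgroup of index two that is not
invariably generated.
\end{corollary}
\begin{proof}
Put $\Lambda=\Gamma(3)\rtimes\langle\sigma_0\rangle$ and
\[
 \widetilde\Lambda=\{(\gamma,k)\in\Lambda\times\ZZ:\
 \gamma\in\Gamma(3)\sigma_0^k\}.
\]
This group has index two in $\Lambda\times\ZZ$, so it is finitely
presented and linear over $\ZZ$. An element of finite order has $k=0$ and
$\gamma\in\Gamma(3)$, and is therefore trivial. The projection onto
$\Lambda$ has central kernel $\{1\}\times2\ZZ$. A subgroup meeting every
conjugacy class of $\widetilde\Lambda$ contains this kernel, and it maps
onto $\Lambda$ by Theorem~\ref{main}(b). It is thus the whole group. The
elements with $k$ even form the subgroup $\Gamma(3)\times2\ZZ$ of index
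two. If $H<\Gamma(3)$ is the free group given by Theorem~\ref{main}(a),
then $H\times2\ZZ$ is a proper subgroup of $\Gamma(3)\times2\ZZ$ meeting
all its conjugacy classes.
\end{proof}

\end{document}
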